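# One far-field pattern determines a polyhedral obstacle: impedance, electromagnetic and elastic boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that one far-field pattern at one frequency determines an arbitrary polyhedral obstacle and its boundary condition. The obstacle need not be convex or connected. The result covers acoustic impedance conditions in every dimension $n\ge2$, impedance conditions for Maxwell's equations, and rigid or traction-free boundaries in elasticity. These conditions have no point-to-point reflection principle. We recover one in a quotient in which all long words of order-lowering operators vanish.

## 1. Introduction

Schiffer's problem asks whether the far field of a single incident wave determines an obstacle. For polyhedra the answer is known to be yes when the boundary condition reflects waves from point to point. We settle the problem for the standard conditions that do not.

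### Setting and results

A *polyhedral obstacle* is a nonempty finite union $D\subset\mathbb R^n$, $n\ge2$, of compact convex $n$-dimensional polytopes such that $G=\mathbb R^n\setminus D$ is connected. We cut $\partial D$ into finitely many convex $(n-1)$-polytopes, called *faces*, so that $D$ is a half-space near each relative interior point of a face. The normal $\nu$ points into $G$. We consider three models in $G$.

**(A) Acoustics.** $\Delta u+k^2u=0$, $k>0$. On each face, either $u=0$ or $\partial_\nu u+\eta u=0$. Here $\eta$ is the restriction of an entire function on $\mathbb C^n$, such as a constant or a polynomial. It may change from face to face.

**(M) Electromagnetism** ($n=3$). $\operatorname{curl}E=ikH$ and $\operatorname{curl}H=-ikE$, $k>0$. On each face $\alpha\,\nu\times H=\beta\,(\nu\times E)\times\nu$, with complex constants $(\alpha,\beta)\ne(0,0)$ depending on the face.

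**(E) Elasticity.** $\mu\Delta u+(\lambda+\mu)\nabla\operatorname{div}u+\omega^2u=0$, with $\omega,\mu>0$ and $n\lambda+2\mu>0$. Each face is either rigid ($u=0$) or traction-free.

The total field is the sum of an incident field, which solves the equations in all of $\mathbb R^n$, and a scattered field, which satisfies the Sommerfeld, Silver–Müller or Kupradze radiation condition. Near relative interior points of faces, the total field is a weak solution of class $H^1$, or $H(\operatorname{curl})$ in (M). In (E), the far-field pattern includes both its pressure and shear parts.

**Theorem 1.** *Fix one of the models (A), (M), (E) and its background constants. Let $D_1,D_2$ be polyhedral obstacles, each with its own boundary conditions and its own incident field. If the two far-field patterns are equal and not identically zero, then $D_1=D_2$. If the incident fields are also equal, the boundary conditions agree almost everywhere.*

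**Corollary 2.** *Assume the usual sign conditions on the faces: $\operatorname{Im}\eta\ge0$ in (A), and $\operatorname{Re}(\bar\alpha\beta)\ge0$ in (M). In each of the three models, the far-field pattern of any one nonzero plane wave determines a polyhedral obstacle and its boundary conditions.*

In Theorem 1, "entire" cannot be weakened to "real-analytic". In $\mathbb R^3$ put $r=|x|$, and take the incident field $-2i\sin(kr)/r$ and the scattered field $e^{ikr}/r$. Their sum is $e^{-ikr}/r$. On *every* convex polyhedron with $0$ in its interior, it satisfies the impedance condition with $\eta=(ik+1/r)(x\cdot\nu)/r$. This $\eta$ is real-analytic on the whole plane of each face, and $\operatorname{Im}\eta>0$.

### Previous results

*Point-to-point reflection.* After Cheng and Yamamoto [CY], uniqueness with one wave was proved for sound-soft polyhedra by Alessandrini and Rondi [AR] (see also [LZ1]), for sound-hard ones by Elschner and Yamamoto [EY1], and for perfect conductors by Liu [L]. The elastic conditions of the third and fourth kind are treated in [EY2]. Rondi [R] gives a unified account.

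*Acoustic impedance.* Hu, Salo and Vesalainen [HSV] record non-convex polyhedra of impedance type as an open problem. Partially coated polyhedra were studied in [LZ2], but Hu and Vashisth [HV] report a serious gap in the proof of its Theorem 2.1. They prove uniqueness for one connected polygon in the plane, allowing entire impedances. In three dimensions, the available results concern convex polyhedra or corners visible from infinity [HVY, CDLZ]. For related stability estimates see [St].

*Electromagnetic impedance.* Hu, Vashisth and Yang [HVY] treat convex polyhedra and note that their proof does not apply to non-convex ones. The results of [DLZZ] are local at corners and involve conditions on the angles.

*Elasticity.* Convex rigid polyhedra are treated in [HKS]. Elschner and Hu [EH] prove uniqueness for one connected rigid polygon, and remark that three dimensions can be handled analogously. In October 2026, Hu, Rana and Vashisth [HRV] proved uniqueness for one connected traction-free polygon in the plane.

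**What is new.** Theorem 1 has no hypothesis on convexity, connectedness or angles. To our knowledge it is the first proof for general three-dimensional polyhedra with acoustic impedance, electromagnetic impedance or traction-free boundaries. It also allows several elastic obstacles with mixed faces, and it determines the shape without knowledge of the incident wave. Screens and penetrable bodies are not treated.

### Method

Our use of lowering letters echoes Wang and Yao's work on the kaleidoscope Yang–Baxter algebra [WY]. Their letters are mirror operators divided by the normal momentum. Every letter lowers one common flag, so all long mixed words vanish term by term. A product of leading coefficients decides which words survive.

We use an analogous mechanism for the infinite filtration by order; no theorem of [WY] is used. An impedance, or a difference of squared wave numbers, becomes a lowering letter after division by a power of the normal momentum. A word with $j$ such letters has size $C^jj^{-j}$. Modulo quantities this small, the reflection series terminate and become local.

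Truncating series in this way is familiar from the calculus of analytic symbols [BK, S]. The geometric step combines Schiffer's bounded region [LP], the path arguments of [AR, LZ1, EH], and the unfolding of billiards.

### Standard facts

**(F1)** [CK] Let $f$ be a radiating solution of $\Delta f+k^2f=0$ in $|x|>R$. Its far-field pattern is a fixed nonzero multiple of
$$F_f(\zeta)=\int_{|y|=R+1}\big(f\,\partial_\nu e^{-ik\zeta\cdot y}-e^{-ik\zeta\cdot y}\,\partial_\nu f\big)\,ds(y),\qquad \zeta\in S^{n-1}.$$
If $F_f=0$, then $f=0$ (Rellich's lemma). For a polynomial $P$, the function $P(\partial)f$ is radiating and $F_{P(\partial)f}(\zeta)=P(ik\zeta)F_f(\zeta)$.

**(F2)** [M, Ch. 6], [CDN] An $H^1$ solution of (A) or (E) extends real-analytically across each relative interior point of a face. This is analytic boundary regularity for elliptic boundary value problems.

**(F3)** A Helmholtz solution $f$ on $\mathbb R^n$ extends to an entire function on $\mathbb C^n$, because $e^{ky}f(x)$ is harmonic on $\mathbb R^{n+1}$.

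## 2. A calculus in which long words vanish

Throughout, $j=1,2,\dots$ and $\hbar=1/j$. Let $\Omega\subset\mathbb R^n$ be open and connected.

A sequence $f=(f_j)$ of analytic functions on $\Omega$ is *tame* if each point of $\Omega$ is the centre of a complex ball on which all $f_j$ are holomorphic and $|f_j|\le C^j$. It is *negligible* if, moreover, $(\sup|f_j|)^{1/j}\to0$ on some complex ball about each point. Let $\mathcal M(\Omega)$ be the space of tame sequences modulo negligible ones. An analytic function is regarded as a constant sequence.

**Lemma 3.** *A tame sequence that is negligible near one point is negligible on $\Omega$.*

*Proof.* The set of points near which it is negligible is open. Let $x\in\Omega$ be in the closure of this set, with $|f_j|\le C^j$ on the complex ball $B(x,4r)$. Choose $x_1$ in the set with $|x_1-x|<r$. Hadamard's three-circles theorem, applied on complex lines through $x_1$, shows that $f$ is negligible on $B(x_1,2r)$. So the set is also closed. ∎

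Consider operators $Q$ depending on $j$ and possibly on other parameters. We say that $Q$ has *size* $a$ if, for all concentric complex balls $B\Subset B'$,
$$\sup_B|Q\phi|\le C^j a\,\sup_{B'}|\phi|\qquad(\phi\text{ holomorphic on }B'),$$
with $C$ independent of $j$ and of the parameters. Sizes multiply when a bounded number of operators are composed. An operator of size $\varepsilon_j^{\,j}$ with $\varepsilon_j\to0$ acts as zero on $\mathcal M(\Omega)$.

**Lemma 4 (words).** *Fix $c\geq1$ and finitely many differential operators with polynomial coefficients, called letters. Let $W$ be a word of at most $cj$ letters whose orders sum to at most $N$. Then $\hbar^NW$ has size $1$. In particular, $\hbar^{N+j}W$ acts as zero on $\mathcal M(\Omega)$.*

*Proof.* Insert $\lceil cj\rceil$ equally spaced balls between $B$ and $B'$. By Cauchy's estimates, a letter of order $m$ has norm at most $C_0j^m$ from one ball to the next. Multiply these bounds. ∎

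Let $\mathcal A$ be the algebra of sequences $Q=(Q_j)$ of differential operators of size $1$ whose coefficients are polynomials of degree $O(j)$. It acts on $\mathcal M(\Omega)$ and contains every fixed operator with polynomial coefficients.

Let $P=P(\partial)$ have constant coefficients, order $m$, and leading homogeneous part $P_m$. Call $P$ *admissible* if $P_m(a-ib)\ne0$ for a dense set of orthonormal pairs $(a,b)$ in $\mathbb R^n$. This set is automatically open, so products of admissible operators are admissible.

In orthonormal coordinates $x=(x',t)$, every nonzero polynomial in $\partial_t$ is admissible. So is every nonzero polynomial in the tangential Laplacian $\Delta'$, because $\xi'\cdot\xi'=-\xi_n^2$ for $\xi=a-ib$.

Put $[P]=((\hbar^mP)^j)_j\in\mathcal A$, so that $[P][P']=[PP']$. For a finite tuple $U=(U_i)$ of analytic functions on $\Omega$, define
$$\langle U\rangle=\Big\{f\in\mathcal M(\Omega):\ [P]f\in\sum_i\mathcal A\,U_i\ \text{ for some admissible }P\Big\}.$$
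Write $U\sim V$ if $\langle U\rangle=\langle V\rangle$.

**Lemma 5.**

1. *$\langle U\rangle$ is an $\mathcal A$-module. If $P$ is admissible and $[P]f$ or $Pf$ lies in $\langle U\rangle$, then so does $f$. Hence $U\sim V$ exactly when the components of each tuple lie in the module of the other.*
2. *$\langle U\rangle$ contains every entire function.*
3. *If $U,V$ are analytic on $\Omega$ and $U\sim V$ on some ball, then $U\sim V$ on $\Omega$.*
4. *If $U\sim V$ and $h$ is a Euclidean isometry, then $U\circ h\sim V\circ h$.*

*Proof.* (1) The operators $[P]$ commute, so $\langle U\rangle$ is a vector space. Let $Q\in\mathcal A$ have coefficients of degree at most $cj$, with $c$ an integer. Put $p=\hbar^mP$ and $N=c+1$. Commutation with $p$ lowers the degree of the coefficients. Therefore
$$p^{Nj}Q_j=\sum_{i=0}^{cj}\binom{Nj}{i}(\operatorname{ad}_p^iQ_j)\,p^{Nj-i}=Q_j'\,p^j .$$
Each $\operatorname{ad}_p^iQ_j$ is a signed sum of $2^i$ operators $p^aQ_jp^{i-a}$, so $Q'\in\mathcal A$. The identity $[P^N]Q=Q'[P]$ shows that $Q$ preserves $\langle U\rangle$.

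The assertion about $[P]f$ follows from the definition. The one about $Pf$ follows from $[P]f=(\hbar^{mj}P^{j-1})Pf$.

(2) If $f$ is entire, Cauchy's estimates give $|\hbar^j\partial_1^jf|\le C_\rho\,\rho^{-j}$ on any fixed complex ball, for every $\rho$. Thus $[\partial_1]f=0$.

(3) Apply Lemma 3 to the relations $[P]V_l-\sum_i Q_iU_i=0$, and to those with $U$ and $V$ exchanged.

(4) Isometries preserve tameness, negligibility, $\mathcal A$ and admissibility. ∎

The next lemma shows that this calculus still detects radiating waves.

**Lemma 6.** *Let $f$ be a radiating Helmholtz solution in $|x|>R$, and let $W$ be a tuple analytic in the ball $|x|<R+2$. If $f\in\langle W\rangle$ on the shell $R<|x|<R+2$, then $f=0$.*

*Proof.* There are an admissible $P$ of order $m$ and a tame sequence $g=(g_j)$ on the whole ball such that $[P]f=g$ on the shell. Then $(\Delta+k^2)g$ is negligible on the shell. By Lemma 3 it is negligible on the ball.

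The integral in (F1) makes sense for complex $\zeta$ with $\zeta\cdot\zeta=1$. Green's identity gives
$$F_{g_j}(\zeta)=-\int_{|y|<R+1}e^{-ik\zeta\cdot y}(\Delta+k^2)g_j\,dy.$$
Hence, for some $\varepsilon_j\to0$,
$$|F_{(\hbar^mP)^jf}(\zeta)|\le\varepsilon_j^{\,j}\,e^{C|\zeta|}.\tag{1}$$

Take an orthonormal pair with $P_m(a-ib)\neq0$, and put
$$\zeta(z)=\tfrac12\big(z(a-ib)+z^{-1}(a+ib)\big),\qquad z\in\mathbb C\setminus\{0\}.$$
Then $\zeta(z)\cdot\zeta(z)=1$, and $|z|=1$ gives the real great circle through $a$ and $b$. By (F1) and analytic continuation in $z$, the left side of (1) equals $|\hbar^mP(ik\zeta(z))|^j\,|F_f(\zeta(z))|$.

On the circle $|z|=j$, the quantity $|\hbar^mP(ik\zeta(z))|$ tends uniformly to $(k/2)^m|P_m(a-ib)|>0$. So for large $j$,
$$\max_{|z|=j}|F_f(\zeta(z))|\le(C'\varepsilon_j)^j .$$
By Cauchy's estimates, every Laurent coefficient of $F_f(\zeta(z))$ is zero. Thus $F_f(a)=0$ for a dense set of unit vectors $a$, and $f=0$ by (F1). ∎

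## 3. Rooms of mirrors

Write $\sigma_\Pi$ for reflection in a hyperplane $\Pi$.

**Definition.** Let $U$ be an analytic tuple on a connected open set $\Omega$. We call $(\Omega,U)$ a *room* if there is a finite family $\mathcal P$ of hyperplanes covering $\partial\Omega$ with the following property. Let $z\in\partial\Omega$ lie on exactly one $\Pi\in\mathcal P$. Let $B$ be a sufficiently small ball centred at $z$, and let $B^+$ be a component of $B\setminus\Pi$ contained in $\Omega$. Then there is an analytic tuple $V$ on $B$ with
$$V\sim U\ \text{ on }B^+,\qquad V\circ\sigma_\Pi\sim V\ \text{ on }B.\tag{2}$$

Call a tuple *radiating* if each component is a radiating Helmholtz solution. The components may have different wave numbers.

**Proposition 7.** *Let $U$ be a radiating tuple in the exterior $G$ of a polyhedral obstacle $D$. If $(\Omega_0,U)$ is a room for some nonempty bounded $\Omega_0\subset G$, then $U=0$.*

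*Proof.* Choose $R$ with $D\cup\Omega_0\subset\{|x|<R\}$. Let $\Gamma$ be the countable group generated by the reflections in the hyperplanes of $\mathcal P$. Let $Z$ be the union of the pairwise intersections of these hyperplanes.

*Step 1: a generic path.* Choose a polygonal path $c:[0,1]\to G$ with $c(0)\in\Omega_0$ and $|c(1)|>3R+2$. We require that no vertex lies on a hyperplane $\gamma\Pi$, with $\gamma\in\Gamma$ and $\Pi\in\mathcal P$, and that $c$ avoids every $\gamma Z$. To achieve this, perturb the vertices one after another. Each has to avoid only countably many hyperplanes.

*Step 2: folding the path into $\Omega_0$.* We construct times $0=s_0<s_1<\cdots$ and isometries $h_0=\mathrm{id},h_1,\ldots\in\Gamma$ such that, for $s$ slightly greater than $s_i$,
$$h_ic(s)\in\Omega_0,\qquad U\sim U\circ h_i\ \text{ near }c(s).\tag{3}$$
This holds for $i=0$. By Lemma 5(3), it persists until the first later time $s_{i+1}$ at which $z=h_ic(s_{i+1})$ lies in $\partial\Omega_0$. If there is no such time, we stop.

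By Step 1, $z$ lies on exactly one $\Pi\in\mathcal P$, and $h_ic$ crosses $\Pi$ transversally, arriving from a half-ball $B^+\subset\Omega_0$. Take $V$ as in (2). Both $U$ and $V\circ h_i$ are analytic on a small ball about $c(s_{i+1})$, and they are equivalent on an open part of it. So on this ball
$$U\sim V\circ h_i\sim V\circ\sigma_\Pi h_i .$$
Put $h_{i+1}=\sigma_\Pi h_i$. For $s$ slightly greater than $s_{i+1}$, the point $h_{i+1}c(s)$ is in $B^+$, where $V\sim U$. This gives (3) for $i+1$.

*Step 3: the construction stops.* Otherwise $s_i\uparrow s_*$. The folded path has the same speed as $c$, so the points $z_i=h_ic(s_i)$ converge to some $z_*$. Since $\mathcal P$ is finite, the hyperplane $\Pi_i$ used at $z_i$ contains $z_*$ for all large $i$. Hence $h_i^{-1}z_*$ is eventually a fixed point $q$.

Since $|c(s_i)-q|=|z_i-z_*|\to0$, we have $q=c(s_*)$. For large $i$, the hyperplane $h_i^{-1}\Pi_i$ therefore contains two distinct points $c(s_i)$ and $c(s_*)$ of one edge of $c$. It then contains a vertex, contrary to Step 1.

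*Step 4: conclusion.* We obtain $h\in\Gamma$ with $y=hc(1)\in\Omega_0$ and $U\sim U\circ h^{-1}$ near $y$. The isometry $h^{-1}$ maps the ball $|x|<R+2$ to points within distance $2R+2$ of $c(1)$, hence into $|x|>R$. So $W=U\circ h^{-1}$ is analytic on that whole ball.

The set $G\cap\{|x|<R+2\}$ is connected, because a path in $G$ from any of its points to infinity meets the connected shell $R<|x|<R+2$ before leaving the ball. By Lemma 5(3), $U\sim W$ on this set, and in particular on the shell. Lemma 6 and analyticity give $U=0$. ∎

**Proposition 8.** *Let $D_1,D_2$ be polyhedral obstacles with exteriors $G_1,G_2$. Let $U_1,U_2$ be radiating tuples such that $(G_1,U_1)$ and $(G_2,U_2)$ are rooms. If $U_1=U_2\not\equiv0$ outside a ball, then $D_1=D_2$.*

*Proof.* Let $\Omega$ be the unbounded component of $G_1\cap G_2$. By analyticity, $U_1=U_2$ on $\Omega$.

Suppose $D_1\ne D_2$. Each obstacle is the closure of its interior, so we may assume that $G_1$ meets the interior of $D_2$. Then the bounded open set $G_1\setminus\overline\Omega$ is nonempty. Let $\Omega_0$ be one of its components. We have $\partial\Omega_0\subset\partial D_1\cup\partial D_2$. We claim that $(\Omega_0,U_1)$ is a room, for the union of the two families of hyperplanes.

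Take $z,\Pi,B$ and $B^+\subset\Omega_0$ as in the definition. If $z\in\partial D_1$, then (2) holds by hypothesis.

Otherwise we may assume $B\subset G_1$. Then $z\in\partial\Omega\cap G_1\subset\partial D_2$. The other half-ball $B^-$ meets $\Omega$ and misses $\partial\Omega$, so $B^-\subset\Omega$. The hypothesis on $(G_2,U_2)$ gives a tuple $V$ on $B$ with $V\circ\sigma_\Pi\sim V$, and with $V\sim U_2=U_1$ on $B^-$. Since $U_1$ is analytic on $B$, Lemma 5(3) gives $V\sim U_1$ on $B^+$ too.

This proves the claim. Proposition 7 now gives $U_1=0$, a contradiction. ∎

## 4. Every face is a mirror

We verify (2) for the total field at a relative interior point of a face. Use orthonormal coordinates $(x',t)$ centred there, with $G$ locally equal to $\{t>0\}$. Let $\sigma(x',t)=(x',-t)$. Rotating the components of a vector field does not change their module. We shrink the ball about the origin when necessary.

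Write $f^e$ and $f^o$ for the even and odd parts of $f$ in $t$. Put $\Lambda=-\Delta'-k^2$, so that the Helmholtz equation reads $\partial_t^2f=\Lambda f$. The even analytic solution with trace $g(x')$ on $t=0$ is
$$\mathcal Eg=\sum_{m\ge0}\frac{t^{2m}}{(2m)!}\Lambda^mg .\tag{4}$$
If $g$ is bounded and holomorphic on a complex ball, Lemma 4 gives
$$|\Lambda^mg|\le C^m(2m)!\,\sup|g|\tag{5}$$
on a smaller ball. Thus $\mathcal E$ is a bounded map into the holomorphic functions on a fixed complex ball about $0$.

### 4.1. Acoustic faces

By (F2), $u$ is analytic near $0$. On a Dirichlet face $u$ is odd, so $V=u$ satisfies (2).

**Proposition 9.** *If $\partial_tu+\eta(x')u=0$ on $t=0$, with $\eta$ entire, then $u\circ\sigma\sim u$ near $0$.*

*Proof.* It suffices to show $u^e\in\langle u\rangle$. Then $u\circ\sigma=2u^e-u\in\langle u\rangle$, and composing with $\sigma$ gives the reverse inclusion.

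Let $g=u|_{t=0}$. Then $u^e=\mathcal Eg$ and $\partial_tu^o=-\mathcal E(\eta g)$, so
$$\partial_tu^e-\mathcal E(\eta g)=\partial_tu.\tag{6}$$

*The letters.* Let $P=\partial_t\Lambda$, which is admissible of order $3$, and let $p=\hbar^3P$. Put
$$Y_0=\Lambda,\qquad Y_i=\partial_t\big(x_i\Lambda-(t\partial_t+2)\partial_i\big)\quad(1\le i<n).$$
From (4) and $\Lambda^{m+1}x_i=x_i\Lambda^{m+1}-2(m+1)\partial_i\Lambda^m$, we get
$$P\,\mathcal E(x_if)=Y_i\,\mathcal Ef\qquad(1\le i<n)\tag{7}$$
for every analytic $f(x')$.

Differential operators with polynomial coefficients form the Weyl algebra, which embeds in its skew field of fractions. In that field put $X_i=P^{-1}Y_i$, so that $X_0=\partial_t^{-1}$. Only actual differential operators will be applied to functions.

The coefficients of $Y_i$ have degree at most one, so the commutator $[P,Y_i]$ commutes with $P$. Hence, for $M\ge2$,
$$p^MX_i=\hbar^6\big(Y_iP+(M-1)[P,Y_i]\big)\,p^{M-2}.\tag{8}$$
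Here $Y_iP$ has order at most $6$ and $[P,Y_i]$ has order at most $5$. For $i=0$, the factor before $p^{M-2}$ is $\hbar\cdot\hbar^5\Lambda P$, and $\Lambda P$ has order $5$. So the lowering letter $X_0$ leaves a spare factor $\hbar$. Iterating (8) and using Lemma 4 gives:

> $(*)$ Let $w$ be a word of length $\ell$ in $X_0,\dots,X_{n-1}$ containing $r$ letters $X_0$. If $N\ge0$ and $N+2\ell\le M\le4j$, then $p^Mwp^{-N}$ is a differential operator of size $\hbar^r$, with coefficients of degree at most $\ell$.

For a multi-index $\gamma\in\mathbb N^{n-1}$, put $X^\gamma=X_1^{\gamma_1}\cdots X_{n-1}^{\gamma_{n-1}}$. Induction using (7) and (8) gives
$$(p^MX^\gamma)\,\mathcal Eg=p^M\mathcal E(x'^\gamma g)\qquad(M\ge2|\gamma|).\tag{9}$$

*The truncated equation.* Write $\eta=\sum\eta_\gamma x'^\gamma$, and let $\eta_{\ge j}$ be the sum of its terms of degree at least $j$. Set
$$K_j=\sum_{|\gamma|<j}\eta_\gamma X_0X^\gamma .$$
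By (6) and (9),
$$\big(p^{2j}(1-K_j)\big)u^e=p^{2j}u+\hbar^3\Lambda\,p^{2j-1}\mathcal E(\eta_{\ge j}\,g).\tag{10}$$
The last term is negligible, because $\eta$ is entire and $\mathcal E$ is bounded.

*The Neumann series terminates.* Let $S_j$ be the sum of all products
$$(\eta_{\gamma^1}X_0X^{\gamma^1})\cdots(\eta_{\gamma^r}X_0X^{\gamma^r}),\qquad r\ge0,\tag{11}$$
whose length $\ell=\sum_i(|\gamma^i|+1)$ is at most $j$. Then $S_j(1-K_j)=1-R_j$, where $R_j$ is a sum of products (11) with $j<\ell\le2j$. Each of the two sums has at most $n^{2j+1}$ terms.

The numbers $\eta_\gamma$ are bounded, so $(*)$ shows that $Q_j=p^{4j}S_jp^{-2j}$ defines an element $Q\in\mathcal A$. Since $\eta$ is entire,
$$\varepsilon_j=\sup_\gamma\,(\hbar|\eta_\gamma|)^{1/(|\gamma|+1)}\longrightarrow0 .$$
By $(*)$, each term of $p^{4j}R_j$ has size $\prod_i\hbar|\eta_{\gamma^i}|\le\varepsilon_j^{\,\ell}$, which is at most $\varepsilon_j^{\,j}$ for large $j$. So $p^{4j}R_j$ acts as zero on $\mathcal M$.

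Applying $Q_j$ to (10) now gives $[P]^4u^e=Q[P]^2u$. Hence $u^e\in\langle u\rangle$. ∎

### 4.2. Electromagnetic faces

**Proposition 10.** *In model (M), the tuple $U=(E,H)$ satisfies (2).*

*Proof.* On the half-ball $t>0$ put
$$V=(V_1,V_2)=(\alpha H_2+\beta E_1,\ \alpha H_1-\beta E_2).$$
The boundary condition says that $V$ has zero trace.

We claim that the odd extension of $V$ solves the Helmholtz equation. Mollify $(E,H)$ in $x'$. Maxwell's equations, together with $\operatorname{div}E=\operatorname{div}H=0$, express $\partial_t(E,H)$ through $(E,H)$ and their tangential derivatives. So the mollified fields are smooth up to $t=0$, and the classical odd reflection applies to the mollified $V$. The claim follows on passing to the limit in $L^2$. Thus the extension is analytic, and $V\circ\sigma=-V$.

It remains to show that the components of $U$ lie in $\langle V\rangle$ for $t>0$. Maxwell's equations give
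$$\partial_1V_1-\partial_2V_2=-(\beta\partial_t+ik\alpha)E_3,\qquad \partial_2V_1+\partial_1V_2=-(\alpha\partial_t+ik\beta)H_3 .$$
Both operators on the right are admissible, so $E_3,H_3\in\langle V\rangle$. Next,
$$\Delta'E_1=-\partial_1\partial_tE_3-ik\partial_2H_3,\qquad \Delta'E_2=-\partial_2\partial_tE_3+ik\partial_1H_3 .$$
The same identities hold with $(E,H)$ replaced by $(H,-E)$. Since $\Delta'$ is admissible, the remaining four components lie in $\langle V\rangle$. ∎

### 4.3. Elastic faces

Put $k_p^2=\omega^2/(\lambda+2\mu)$ and $k_s^2=\omega^2/\mu$. Write $u=\nabla\varphi+w$ with $\varphi=-k_p^{-2}\operatorname{div}u$. Then
$$(\Delta+k_p^2)\varphi=0,\qquad(\Delta+k_s^2)w=0,\qquad\operatorname{div}w=0.$$
A face converts each type of wave into the other. We first represent this conversion in $\mathcal A$.

Let $\Lambda=-\Delta'-k_p^2$ and $\delta=k_p^2-k_s^2$, so that $\Lambda+\delta=-\Delta'-k_s^2$. Put $L=[\Lambda]$ and $\theta=\frac12t\partial_t$. For an operator $\rho=c_1\theta+c_2$ with constants $c_1,c_2$, define
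$$T(\rho)_j=\sum_{l=0}^j\hbar^{2l}\delta^l\binom{\rho}{l}(\hbar^2\Lambda)^{j-l}.$$
This is the binomial series of $(1+\delta\Lambda^{-1})^\rho$ in the lowering letter $\delta\Lambda^{-1}$, truncated and multiplied by $L$.

For $l\le j$, the operator
$$\binom\rho l=\frac{j^l}{l!}\prod_{i=0}^{l-1}(\hbar\rho-\hbar i)$$
has size $1$, by Lemma 4 and $j^l/l!\le e^j$. So $T(\rho)\in\mathcal A$. It commutes with tangential derivatives.

**Lemma 11.** *As operators on $\mathcal M$,*
$$T(\rho)T(\rho')=L\,T(\rho+\rho'),\quad T(0)=L,\quad \Lambda T(1)=L(\Lambda+\delta),\quad\partial_tT(\theta)=T(\theta+\tfrac12)\partial_t .\tag{12}$$
*If $v_p,v_s$ are even analytic Helmholtz solutions with wave numbers $k_p,k_s$ and the same trace on $t=0$, then $Lv_s=T(\theta)v_p$ near $0$.*

*Proof.* In the product $T(\rho)T(\rho')$, the terms with $l+l'\le j$ sum to $LT(\rho+\rho')$ by Vandermonde's identity. The other terms have size $\hbar^{2j}$, so their sum acts as zero. The next two identities follow from the definition. The last follows from $\partial_t\theta=(\theta+\frac12)\partial_t$.

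Let $g$ be the common trace. Expanding $(\Lambda+\delta)^m$ in (4) gives
$$v_s=\sum_{l\ge0}\delta^lf_l,\qquad f_l=\sum_{m\ge l}\binom ml\frac{t^{2m}}{(2m)!}\Lambda^{m-l}g .$$
Use (5), $\binom ml\le2^m$ and $(2m)!\ge(2l)!\,(2m-2l)!$. On a small complex ball, they give absolute convergence and $|f_l|\le C/(2l)!$. So the tail $\sum_{l>j}\delta^lf_l$ is negligible.

Since $\theta t^{2m}=mt^{2m}$, we have $\Lambda^lf_l=\binom\theta l v_p$. Therefore $(\hbar^2\Lambda)^j\sum_{l\le j}\delta^lf_l=T(\theta)_jv_p$. ∎

**Proposition 12.** *On a rigid or traction-free face, the tuple $U=(\varphi,w)$ satisfies $U\circ\sigma\sim U$ near $0$.*

*Proof.* By (F2), $U$ is analytic near $0$. Put $\psi=w_n$, and for $i,l<n$ put
$$\chi_{il}=\partial_iw_l-\partial_lw_i=\partial_iu_l-\partial_lu_i.$$
Since $\Delta'w_i=-\partial_i\partial_t\psi-\sum_{l<n}\partial_l\chi_{il}$, we have $U\sim(\varphi,\psi,(\chi_{il}))$.

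On a rigid face $\chi_{il}=0$, so $\chi_{il}$ is odd. On a traction-free face $\partial_tu_i=-\partial_iu_n$, so $\partial_t\chi_{il}=0$ there and $\chi_{il}$ is even. It therefore suffices to prove $\varphi^e,\psi^e\in\langle U\rangle$.

Take the normal component of the boundary condition and the tangential divergence of its tangential part. Using the equations for $\varphi$ and $w$, we obtain on $t=0$
$$b_1\partial_t\psi=a_1\varphi,\qquad b_2\psi=a_2\partial_t\varphi,$$
with the following tangential operators.

| | $a_1$ | $b_1$ | $a_2$ | $b_2$ |
|---|---|---|---|---|
| rigid | $\Delta'$ | $1$ | $-1$ | $1$ |
| traction-free | $2\Delta'+k_s^2$ | $2$ | $-2\Delta'$ | $2\Delta'+k_s^2$ |

Apply Lemma 11 to the pairs of even solutions $(a_1\varphi^e,\,b_1\partial_t\psi^o)$ and $(a_2\partial_t\varphi^o,\,b_2\psi^e)$. Write $\equiv$ for congruence modulo $\langle U\rangle$. Since $\varphi^o\equiv-\varphi^e$ and $\psi^o\equiv-\psi^e$, we get
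$$-Lb_1\partial_t\psi^e\equiv a_1T(\theta)\varphi^e,\qquad Lb_2\psi^e\equiv-a_2T(\theta)\partial_t\varphi^e.\tag{13}$$
Apply $b_2$ to the first relation and $b_1\partial_t$ to the second, and add. Using $\partial_t^2\varphi^e=\Lambda\varphi^e$, we find
$$\big(a_1b_2\,T(\theta)-a_2b_1\Lambda\,T(\theta+\tfrac12)\big)\varphi^e\equiv0 .$$
Now apply $a_1b_2\,T(-\theta)+a_2b_1\Lambda\,T(\frac12-\theta)$. By (12) the cross terms cancel, and
$$L^2\mathcal R\,\varphi^e\equiv0,\qquad\mathcal R=(a_1b_2)^2-(a_2b_1)^2(\Delta'+k_p^2)(\Delta'+k_s^2).$$
The operator $\mathcal R$ is a polynomial in $\Delta'$. Its constant term is $-k_p^2k_s^2$ in the rigid case and $k_s^8$ in the traction-free case, where it is Rayleigh's polynomial. So $\mathcal R$ is admissible.

Lemma 5(1) gives $\varphi^e\equiv0$. Since $b_2$ is admissible, the second relation in (13) then gives $\psi^e\equiv0$. ∎

## 5. Proofs of the main results

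**Proof of Theorem 1.** For each obstacle, let $U$ be the total field $u$, $(E,H)$ or $(\varphi,w)$. Let $U^s$ be its scattered part, which is a radiating tuple. By (F3), the components of $U-U^s$ are entire. So $U\sim U^s$ by Lemma 5(2).

Choose a finite family of hyperplanes that contains the hyperplanes of the faces, and such that each relative boundary point of a face lies on at least two members. By Section 4, $(G,U^s)$ is a room. By Rellich's lemma, the two scattered tuples agree outside a ball, and they are not zero. Proposition 8 gives $D_1=D_2$.

If the incident fields agree, the total fields now agree in $G$. Suppose the boundary conditions differ on an open piece of a face. Then the Cauchy data of the total field vanish on a smaller open piece. These data are $(u,\partial_\nu u)$ in (A), the tangential parts of $E$ and $H$ in (M), and the displacement and traction in (E).

By Holmgren's theorem, the total field vanishes in $G$. The scattered field then extends to a solution on all of $\mathbb R^n$, so its far field is zero by (F1) and Green's identity. This contradicts the hypothesis. ∎

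**Proof of Corollary 2.** We must show that a plane wave with direction $d$ has a nonzero far field. Otherwise the plane wave itself satisfies the boundary conditions. A generic line with direction $d$ through the interior of $D$ leaves $D$ through a face with $\nu\cdot d>0$. We derive a contradiction on that face.

In (A), the wave $e^{ikd\cdot x}$ does not vanish. The impedance condition would force $\eta=-ik\,\nu\cdot d$, which has negative imaginary part.

In (M), the plane wave has $\operatorname{Re}\,\nu\cdot(E\times\bar H)=|E|^2\,\nu\cdot d>0$. The boundary condition makes this quantity $0$ if $\alpha=0$, and $-\operatorname{Re}(\beta/\alpha)\,|\nu\times E|^2\le0$ otherwise.

In (E), the wave is $c\,d\,e^{ik_pd\cdot x}+q\,e^{ik_sd\cdot x}$ with $q\cdot d=0$. Note that $k_p\ne k_s$, since $\lambda+\mu>0$. If $\nu\ne d$, the two exponentials are linearly independent on the face. If $\nu=d$, the first term has normal displacement and traction, while the second has tangential ones. In either case each term satisfies the boundary condition separately.

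For each term, the scalar product of the traction with the conjugate displacement must then vanish. These products are $ik_p(\lambda+2\mu)|c|^2\,\nu\cdot d$ and $ik_s\mu|q|^2\,\nu\cdot d$. Hence $c=0$ and $q=0$, a contradiction. ∎

## References

[AR] G. Alessandrini, L. Rondi, *Determining a sound-soft polyhedral scatterer by a single far-field measurement*, Proc. Amer. Math. Soc. 133 (2005), 1685–1691.

[BK] L. Boutet de Monvel, P. Krée, *Pseudo-differential operators and Gevrey classes*, Ann. Inst. Fourier 17 (1967).

[CDLZ] X. Cao, H. Diao, H. Liu, J. Zou, *Two single-measurement uniqueness results for inverse scattering problems within polyhedral geometries*, arXiv:2111.13886.

[CDN] M. Costabel, M. Dauge, S. Nicaise, *Corner Singularities and Analytic Regularity for Linear Elliptic Systems. Part I: Smooth Domains*, 2010.

[CK] D. Colton, R. Kress, *Inverse Acoustic and Electromagnetic Scattering Theory*, Springer.

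[CY] J. Cheng, M. Yamamoto, *Uniqueness in an inverse scattering problem within non-trapping polygonal obstacles with at most two incoming waves*, Inverse Problems 19 (2003), 1361–1384.

[DLZZ] H. Diao, H. Liu, L. Zhang, J. Zou, *Unique continuation from a generalized impedance edge-corner for Maxwell's system and applications to inverse problems*, arXiv:2005.06352.

[EH] J. Elschner, G. Hu, *Uniqueness and factorization method for inverse elastic scattering with a single incoming wave*, arXiv:1904.05093.

[EY1] J. Elschner, M. Yamamoto, *Uniqueness in determining polyhedral sound-hard obstacles with a single incoming wave*, Inverse Problems 24 (2008).

[EY2] J. Elschner, M. Yamamoto, *Uniqueness in inverse elastic scattering with finitely many incident waves*, Inverse Problems 26 (2010).

[HKS] G. Hu, A. Kirsch, M. Sini, *Some inverse problems arising from elastic scattering by rigid obstacles*, Inverse Problems 29 (2013).

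[HRV] G. Hu, V. Rana, M. Vashisth, *Uniqueness in inverse elastic scattering from traction-free polygonal obstacles with a single incoming wave*, arXiv:2610.11535.

[HSV] G. Hu, M. Salo, E. Vesalainen, *Shape identification in inverse medium scattering problems with a single far-field pattern*, arXiv:1507.07846.

[HV] G. Hu, M. Vashisth, *Uniqueness to inverse acoustic scattering from coated polygonal obstacles with a single incoming wave*, arXiv:2005.04676.

[HVY] G. Hu, M. Vashisth, J. Yang, *Inverse time-harmonic electromagnetic scattering from coated polyhedral scatterers with a single far-field pattern*, arXiv:2004.04392.

[L] H. Liu, *A global uniqueness for formally determined inverse electromagnetic obstacle scattering*, arXiv:0801.2623.

[LP] P. Lax, R. Phillips, *Scattering Theory*, Academic Press, 1967.

[LZ1] H. Liu, J. Zou, *Uniqueness in an inverse acoustic obstacle scattering problem for both sound-hard and sound-soft polyhedral scatterers*, Inverse Problems 22 (2006), 515–524.

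[LZ2] H. Liu, J. Zou, *On unique determination of partially coated polyhedral scatterers with far field measurements*, Inverse Problems 23 (2007), 297–308.

[M] C. B. Morrey, *Multiple Integrals in the Calculus of Variations*, Springer, 1966.

[R] L. Rondi, *On unique determination of polyhedral sets*, arXiv:2310.05581.

[S] J. Sjöstrand, *Singularités analytiques microlocales*, Astérisque 95 (1982).

[St] *Stably determining a generalised impedance obstacle from a single far-field pattern*, arXiv:2604.12835.

[WY] Q. Wang, Z. Yao, *Exact chained-word threshold and monotone-path structure in the even root-of-unity Kaleidoscope Yang–Baxter algebra*, arXiv:2609.39262.
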